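\documentclass{llncs}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}

\newtheorem{fact}[theorem]{Fact}
\newcommand{\E}{\mathbb{E}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ent}{\mathcal{E}}

\title{Largest Bucket, Linear Probing, and Min-Wise Hashing with Random Polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}

\begin{document}
\maketitle

\begin{abstract}
A random polynomial with $k$ coefficients is the textbook $k$-independent hash function, and for $k\ge3$ its known guarantees are essentially those of $k$-independence. We prove that it is quadratically better. The results hold for every key set, provided the modulus is as large as in Dietzfelbinger's scheme for hashing without primes.
\begin{itemize}
\item \emph{Concentration.} If $\mu$ keys are expected in an interval, the count is off by a constant factor with probability $O(\mu^{-\binom k2+\eps})$. The exponent $\binom k2$ is optimal. Independence alone gives $\lfloor k/2\rfloor$.
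\item \emph{Largest bucket.} With $n$ keys and $n$ buckets, the largest bucket has expected size $O(n^{2/(k^2-k+2)+\eps})$. Knudsen and St\"ockel showed that $k$-independence allows $\Omega(n^{1/k})$, and hoped to extend this to polynomial hashing. We also rule that out for every prime modulus, large or not.
\item \emph{Linear probing.} Quadratic polynomials build a table in expected linear time, and cubic polynomials give expected constant time for each operation. General families need $4$- and $5$-independence for this.
\item \emph{Min-wise hashing.} With a cubic polynomial, a given key has the smallest of $n$ hash values with probability $O(1/n)$. For $4$-independent families the tight bound is $\Theta((\log n)/n)$.
\end{itemize}
\end{abstract}

\section{Introduction}

A hashing algorithm is usually analyzed by proving a bound for all $k$-independent families and then designing one family for which the bound is tight. The second step shows what cannot be deduced from independence. It does not tell us how the function we would actually implement behaves, and that function is often a random polynomial.

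To hash keys from $[u]=\{0,\dots,u-1\}$ into $[m]$, fix a modulus $R$, pick $a_0,\dots,a_{k-1}\in[R]$ independently and uniformly, and let
\begin{equation}\label{eq:scheme}
A(x)=\sum_{j<k}a_jx^j,\qquad h(x)=\left\lfloor \frac mR\,\bigl(A(x)\bmod R\bigr)\right\rfloor .
\end{equation}
We call the modulus \emph{wide} if $R\ge mu^{k-1}$. It need not be prime. When $R$ and $m$ are powers of two, \eqref{eq:scheme} is the scheme of Dietzfelbinger~\cite{D}, and for $k=2$ it is multiply-shift. In that case the scheme is not even $k$-independent unless $R=\Omega(mu^{k-1})$, as one sees from keys in a progression whose step is a power of two near $u/k$. For large $m$, no modulus makes it $(k+1)$-independent, because the $k$th differences of $A$ vanish.

We show that, despite this, polynomial hashing with a wide modulus behaves in several respects like a $\Theta(k^2)$-independent family. Throughout, $k$ is a constant.

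{\bf Concentration.} Many analyses come down to the number of keys that hash to an interval. Our main theorem bounds the tail of this number with exponent $\binom k2-\eps$, and the exponent $\binom k2$ cannot be exceeded. The constants depend neither on the keys nor on $u$ or $m$. This matters for the last two applications, where even a factor $\log u$ would erase the gain.

{\bf Largest bucket size.} Knudsen and St\"ockel~\cite{KS} gave a $k$-independent family with a bucket of size $\Omega(n^{1/k})$. They noted that it is close to polynomial hashing, and hoped for a true generalization of the lower bound of Alon et al.~\cite{ADMPT} for linear maps. For polynomials modulo an integer we show that the opposite happens. With a wide modulus the exponent is at most about $2/k^2$. For instance, $k=5$ gives $n^{1/11+\eps}$ in place of $n^{1/5}$. With an arbitrary prime modulus the exponent is at most $1/(k+1)$.

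{\bf Linear probing.} Building a table in expected linear time requires $4$-independence in general, and expected constant time for a given key requires $5$-independence~\cite{PPR,PT}. We show that polynomial hashing gets both guarantees with one coefficient less. Degree two is the lowest possible for the first guarantee, since multiply-shift fails~\cite{PT}.

{\bf Min-wise hashing.} For $4$-independent families, the probability that a given key is smallest can be $\Theta((\log n)/n)$~\cite{KS}. Cubic polynomials achieve $O(1/n)$.

\section{Relation to previous work}

Polynomial hashing over a field is due to Wegman and Carter~\cite{WC}. We know of no earlier worst-case bound for $k\ge3$, in any of our applications, that improves on what $k$-independence gives.

The linear case has been studied closely. Alon et al.~\cite{ADMPT} showed that linear maps $\mathbb F^2\to\mathbb F$ can have a bucket of size $\sqrt n$ when $|\mathbb F|=n$ is a square. Modulo a prime, Knudsen~\cite{K} proved the upper bound $O((n\log n)^{1/3})$. Bakshi et al.~\cite{BCKKW} proved the lower bound $\exp(\Omega(\log n/\log\log n))$, and showed that a subpolynomial upper bound would imply a form of the Kakeya conjecture. Our bound for arbitrary prime moduli is a direct extension of Knudsen's argument. For linear probing and min-wise hashing, linear functions lose a logarithmic factor~\cite{BCFM,PPR,PT}.

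Some other families are known to outperform their independence. Examples are simple tabulation~\cite{PT2} and random matrices over $\mathbb F_2$~\cite{JKZ}. Celis et al.~\cite{CRSW} designed a family that attains the optimal largest bucket with $O(\log n\log\log n)$ random bits. Our results do not give shorter seeds than theirs. A polynomial with a wide modulus takes $\Theta(k^2\log u)$ bits when $m\le u$, and our theorem says that the tail exponent grows in proportion to this length.

The exponent $\binom k2$ is the one in Vinogradov's mean value theorem, whose sharp form is due to Bourgain, Demeter and Guth~\cite{BDG} and to Wooley~\cite{W}. We use a congruence version from~\cite{W} as a black box. The idea of weighting an exponential sum by the number of its nonzero terms, inside an induction on scales, comes from refined decoupling~\cite{GIOW}, and similar weights appear in~\cite{W}. These tools lose a factor $u^\eps$. Most of our work goes into removing that loss by means of a local inequality with constant exactly one. Inequalities with constant one play a similar role in the work of Kane and Tao~\cite{KT} on the cube. For degree two, Mudgal~\cite{M} obtained mean value estimates that do not depend on the size of the integers, using incidence geometry.

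\section{Our results}

The main theorem is best stated for hash values in the circle $\T=\mathbb R/\Z$. A \emph{random real polynomial} with $k$ coefficients is the map $P(x)=\sum_{j<k}\theta_jx^j$ from $\Z$ to $\T$, where the $\theta_j$ are independent and uniform in $\T$.

\begin{theorem}\label{thm:main}
Let $P$ be a random real polynomial with $k\ge2$ coefficients and let $S\subseteq\Z$ be finite. For each $x\in S$ let $I_x\subseteq\T$ be an arc. Put $L=|\{x\in S: P(x)\in I_x\}|$ and $\mu=\sum_x|I_x|$.
\begin{enumerate}
\item[(a)] For every $0<\kappa<\binom k2$ there are $C$ and $p$, depending only on $k$ and $\kappa$, such that for all $t>0$,
\begin{equation}\label{eq:main}
\Pr\bigl(|L-\mu|\ge t\bigr)\le C\Bigl(1+\frac\mu t\Bigr)^p\frac{\mu}{t^{1+\kappa}} .
\end{equation}
\item[(b)] If $0<\kappa<\binom{k-1}2$, then such a bound also holds conditioned on any value of $P(x_0)$, for any integer $x_0\notin S$.
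\end{enumerate}
Part (a) is false for $\kappa>\binom k2$.
\end{theorem}

Taking $t$ proportional to $\mu$ gives the bound $O(\mu^{-\kappa})$. Table~\ref{tab} compares this and the applications below with what independence can give.

\begin{table}
\centering
\begin{tabular}{l|cc}
\hline\hline
 & Worst $k$-independent family & \ Polynomial\\ \hline
$\Pr(L\ge2\mu)$ for large $\mu$ & $\Theta(\mu^{-\lfloor k/2\rfloor})$ \cite{PYY} & $O(\mu^{-\binom k2+\eps})$\\
Largest bucket & $\Theta(n^{1/k})$ \cite{KS} & $O(n^{2/(k^2-k+2)+\eps})$\\
Linear probing, building, $k=3$ & $\Theta(n\log n)$ \cite{PT} & $O(n)$\\
Linear probing, one key, $k=4$ & $\Theta(\log n)$ \cite{PT} & $O(1)$\\
Min-wise probability, $k=4$ & $\Theta((\log n)/n)$ \cite{KS} & $O(1/n)$\\ \hline
\end{tabular}
\vspace{2mm}
\caption{Worst-case bounds over all key sets. The last column is proved here. Its first entry is for real polynomials, and the others are for \eqref{eq:scheme} with a wide modulus.}\label{tab}
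\end{table}

In the next three theorems $h$ is given by \eqref{eq:scheme}, and $S\subseteq[u]$ is any set of $n\ge2$ keys.

\begin{theorem}\label{thm:bucket}
Let $m=n$ and $k\ge2$. The expected size of the largest bucket is
\begin{enumerate}
\item[(a)] $O(n^{2/(k^2-k+2)+\eps})$ for every $\eps>0$, if $R$ is wide;
\item[(b)] $O((n\log n)^{1/(k+1)})$, if $R\ge u$ is prime.
\end{enumerate}
Both bounds also hold for $x\mapsto(A(x)\bmod R)\bmod n$ when $\gcd(n,R)=1$.
\end{theorem}

\begin{theorem}\label{thm:lp}
Let $R$ be wide and let $n\le\alpha m$ for a constant $\alpha<1$. Store $S$ by linear probing in a table of size $m$.
\begin{enumerate}
\item[(a)] If $k\ge3$, the expected time to insert all of $S$ is $O(n)$.
\item[(b)] If $k\ge4$, an operation on any given key $x_0\in[u]$ makes at least $D$ probes with probability $O(D^{-\kappa})$, for every $\kappa<\binom{k-1}2$. In particular, the number of probes has constant mean and variance.
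\end{enumerate}
\end{theorem}

\begin{theorem}\label{thm:min}
Let $R$ be wide, $k\ge4$ and $m\ge n$. For every $x_0\in[u]\setminus S$ we have $\Pr(h(x_0)\le\min h(S))=O(1/n)$.
\end{theorem}

Some questions remain open. We do not know whether the exponent in Theorem~\ref{thm:bucket}(a) is tight for any $k\ge3$, or whether a quadratic gain holds for narrow moduli. We also do not know whether $k=3$ gives constant expected time for every key, or the conclusion of Theorem~\ref{thm:min}. Finally, our constants are very large, and we have not tried to optimize them.

\section{Preliminaries}

We write $e(t)=e^{2\pi it}$ and $\|X\|_p=(\E|X|^p)^{1/p}$. Finite groups carry the uniform distribution. Hidden constants may depend on $k,\kappa,\eps$ and $\alpha$, and on nothing else.

To pass from \eqref{eq:scheme} to real polynomials, let $\theta_j=(a_j+U_j)/R$, where the $U_j$ are independent and uniform in $[0,1)$. Then $P$ is a random real polynomial. For $x\in[u]$ we have $\sum_{j<k}x^j\le u^{k-1}$. So if $R$ is wide, then
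\begin{equation}\label{eq:couple}
P(x)\in\Bigl[\frac{h(x)}m,\frac{h(x)+2}m\Bigr)\pmod 1\qquad\text{for all }x\in[u].
\end{equation}

In Section~\ref{sec:conc} and the appendix we fix a degree $d\ge1$, put $s=\binom{d+1}2$, and let $q$ be the smallest prime larger than $d$. A \emph{class of depth $j$} is a set $a+q^j\Z$ with $a\in[q^j]$. Its \emph{local coordinate} is $y(x)=(x-a)/q^j$. The classes form a $q$-ary tree under inclusion.

For a power $K$ of $q$, let $G_K$ be the additive group of polynomials of degree at most $d$ with coefficients in $K^{-1}\Z/\Z$. Each of them defines a map from $\Z$ to $K^{-1}\Z/\Z$. We use the following theorem of Wooley.

\begin{fact}[{\cite[Corollary 3.2]{W}}]\label{fact:W}
For every $\eps>0$ there is $C=C(d,\eps)$ with the following property. Let $B\ge1$, let $V$ be uniform in $G_{q^B}$, and let $(z_y)_{y\in\Z}$ be a finitely supported complex sequence. For each class $\tau$ of depth $\lceil B/d\rceil$ put $F_\tau=\sum_{y\in\tau}z_ye(V(y))$ and $\rho_\tau=\sum_{y\in\tau}|z_y|^2$. Then
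\[
\E\Bigl|\sum_\tau F_\tau\Bigr|^{2s}\le Cq^{\eps B}\Bigl(\sum_\tau\rho_\tau\Bigr)^{s-1}\sum_{\tau:\,\rho_\tau>0}\rho_\tau^{1-s}\,\E|F_\tau|^{2s}.
\]
\end{fact}

Wooley states this for large $B$. For bounded $B$ it follows from H\"older's inequality.

\section{Concentration}\label{sec:conc}

The idea is to enlarge each arc $I_x$ to $I_x+K^{-1}\Z$ for a constant $K$, and to call $x$ active if it hashes to the enlarged set. Adding a polynomial from $G_K$ to $P$ keeps the active keys active and moves them between the $K$ copies of their arcs. This gives cancellation among the active keys only, however few they are. Within a class we can do the same in the local coordinate, so we get cancellation at every node of the tree.

\subsection{Upper bound}

Call a random function $P:S\to\T$ \emph{$K$-stable} if the following holds. For every class $\tau$, with local coordinate $y$, and every $Q\in G_K$, there is a constant $\gamma\in K^{-1}\Z$ such that $P$ and $P+Q\circ y+\gamma$ have the same distribution as functions on $S\cap\tau$.

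\begin{lemma}\label{lem:key}
For every $0<\kappa<s$ there are $K=q^B>1$, $p>1+\kappa$ and $C$, depending only on $d$ and $\kappa$, with the following property. Let $P:S\to\T$ be $K$-stable and let $c$ be an integer not divisible by $q$. For $x\in S$ let $z_x:\T\to\C$ be measurable, with $|z_x|\le1$ and $z_x(t+1/K)=e(c/K)z_x(t)$. Call $x$ \emph{active} if $z_x(P(x))\ne0$, and let $W$ be the number of active keys. Then
\[
\Bigl\|W^{-\beta}\sum_{x\in S}z_x(P(x))\Bigr\|_p\le C(\E W)^{1/p},\qquad\text{where }\beta=1-\frac{1+\kappa}p .
\]
The random variable on the left is taken to be $0$ when $W=0$.
\end{lemma}

We first deduce the main theorem and then return to the lemma.

\begin{proof}[of the upper bounds in Theorem~\ref{thm:main}]
Take $K,B,p,\beta$ from Lemma~\ref{lem:key}. We first prove \eqref{eq:main} for any $K$-stable $P$ such that every $P(x)$ is uniform and $qP$ has the same distribution as $P$. We may assume $\mu>0$.

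Let $\omega_{x,i}(t)$ be the number of $t'\in I_x$ with $q^it'=t$, and put
\[
X_i=q^{-i}\sum_{x\in S}\omega_{x,i}(q^iP(x)).
\]
Then $X_0=L$ and $\E X_i=\mu$. Since $I_x$ is an arc, $\omega_{x,i}$ is within $1$ of $q^i|I_x|$. Hence $X_i\to\mu$ and $\Delta=\sum_{i\ge0}|X_i-X_{i+1}|$ is finite. Moreover, $|X_i-\mu|\le\Delta$ for all $i$.

Fix $i$ and let $\phi_x(t)=\omega_{x,i}(t)-\omega_{x,i+1}(qt)/q$. Then $|\phi_x|\le2$ and
\[
X_i-X_{i+1}=q^{-i}\sum_x\phi_x(q^iP(x)).
\]
As $\omega_{x,i+1}(qt)=\sum_{j\in[q]}\omega_{x,i}(t+j/q)$, we have $\sum_{j\in[q]}\phi_x(t+j/q)=0$. Write $\phi_x=2\sum_{c\in[K]}z_{x,c}$, where
\[
z_{x,c}(t)=\frac1{2K}\sum_{j\in[K]}e(-cj/K)\,\phi_x(t+j/K).
\]
The terms with $q\mid c$ vanish. For each other $c$, the functions $z_{x,c}$ and the random function $q^iP$ satisfy the hypotheses of Lemma~\ref{lem:key}.

If $z_{x,c}(t)\ne0$, then $\omega_{x,i}$ is nonzero somewhere on $t+K^{-1}\Z$, so $\omega_{x,i+B}(Kt)\ge1$. The number of active keys therefore satisfies
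\[
W\le q^{i+B}X_{i+B}\le q^{i+B}(\mu+\Delta),\qquad \E W\le q^{i+B}\mu .
\]
Summing the bound of the lemma over $c$ gives
\[
\Bigl\|\frac{X_i-X_{i+1}}{(\mu+\Delta)^\beta}\Bigr\|_p=O\bigl(q^{-i}\,q^{i\beta}\,(q^i\mu)^{1/p}\bigr)=O\bigl(q^{-i\kappa/p}\mu^{1/p}\bigr).
\]
Summing over $i$, we get $\E[\Delta^p/(\mu+\Delta)^{p-1-\kappa}]=O(\mu)$. The expression in brackets increases with $\Delta$, and $|L-\mu|\le\Delta$. Markov's inequality now gives \eqref{eq:main}.

For (a), take $d=k-1$. Adding a fixed real polynomial of degree at most $d$ does not change the distribution of $P$, so $P$ is $K$-stable. The other two properties are clear.

For (b), take $d=k-2$. The change of basis from $x^j$ to $(x-x_0)^j$ is unimodular. After translating the keys and the arcs, we may thus assume that $x_0=0$ and $P(x)=\sum_{j=1}^{d+1}\theta_jx^j$. Again $P(x)$ is uniform for $x\neq0$, and $qP$ is distributed as $P$. The distribution of $P$ is invariant under adding any real polynomial $V$ of degree at most $d+1$ with $V(0)=0$.

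Write each key as $x=q^vx'$ with $q\nmid x'$, and split $S$ into at most $K$ groups according to $x'\bmod K$. We claim that $P$ is $K$-stable on each group. Fix a group, and let $\bar x$ be an integer inverse to its common value of $x'$ modulo $K$. Let $\tau$ be a class, and represent $Q\in G_K$ by a real polynomial.
\begin{itemize}
\item If $0\in\tau$, use $V=Q\circ y-Q(0)$.
\item If $0\notin\tau$, all elements of $\tau$ have the same $v$. Use $V(x)=\bar x\,q^{-v}x\,Q(y(x))$, which equals $Q(y(x))$ modulo $1$ on the keys of the group that lie in $\tau$.
\end{itemize}
This proves the claim. Apply \eqref{eq:main} to each group with $t/K$ in place of $t$, and take a union bound. \qed
\end{proof}

We prove Lemma~\ref{lem:key} by descending the tree $H$ levels at a time. The depth of the tree is not bounded, so a step must not lose any constant factor.

For a given $H$, put $N=q^H$, $K=N^d$ and $G=G_K$. A function $F:G\to\C$ is \emph{$\tau$-adapted}, for a class $\tau$, if
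\[
F(Q+V)=e(V(\tau))\,F(Q)\qquad\text{whenever $V\in G$ is constant on $\tau$.}
\]
Here $V(\tau)$ denotes that constant. Linear combinations of the functions $Q\mapsto e(Q(y))$ with $y\in\tau$ are $\tau$-adapted. If $\tau\subseteq\sigma$, then a $\tau$-adapted function is also $\sigma$-adapted.

The next lemma is the lossless step. It gains over the triangle inequality on the first $H-\ell$ levels and claims nothing on the last $\ell$.

\begin{lemma}\label{lem:window}
Let $0<\nu<s$ and let $g\ge2$ be an integer. There are integers $\ell\ge1$ and $p>2s$ such that the following holds with $H=g\ell$ and $r=p/(p-\nu)$. For each class $\tau$ of depth $H$ let $F_\tau$ be $\tau$-adapted. For each class $\sigma$ of depth $H-\ell$ put $a_\sigma=\sum_{\tau\subseteq\sigma}\|F_\tau\|_p$. Then
\[
\Bigl\|\sum_\tau F_\tau\Bigr\|_p^r\le\sum_\sigma a_\sigma^r .
\]
\end{lemma}

The keys might branch only on the levels where Lemma~\ref{lem:window} gains nothing. To deal with this, we run the descent from $g$ different starting depths and interpolate between the results.

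\begin{proof}[of Lemma~\ref{lem:key}]
Choose $g\ge2$ so that $\nu=\kappa g/(g-1)<s$. Take $\ell,p,H,r$ from Lemma~\ref{lem:window}, and let $N,K,G$ be as above.

Let $w_\tau$ be the number of active keys in the class $\tau$. For an active key $x$, let $\tau_i(x)$ be its class of depth $i$, and let $\rho_i(x)=w_{\tau_{i+1}(x)}/w_{\tau_i(x)}\in(0,1]$. This ratio is $1$ for all large $i$, and $\prod_{i\ge0}\rho_i(x)=1/W$.

Give level $i$ the color $\chi(i)=\lfloor i/\ell\rfloor\bmod g$. For $\zeta=(\zeta_0,\dots,\zeta_{g-1})\in\C^g$ and a class $\tau$ of depth $j$, define
\[
T_\tau(\zeta)=\sum_{\text{active }x\in\tau}z_x(P(x))\prod_{i\ge j}\rho_i(x)^{1-(1+\zeta_{\chi(i)})/p}.
\]
This depends only on the restriction of $P$ to $S\cap\tau$. The random variable in the lemma is $T_\Z(\kappa,\dots,\kappa)$.

Fix a color $o$, and let $\xi^o\in\mathbb R^g$ have entry $0$ in position $o$ and $\nu$ in all other positions. We claim that
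\begin{equation}\label{eq:offset}
\|T_\Z(\zeta)\|_p\le N(\E W)^{1/p}\qquad\text{whenever }\operatorname{Re}\zeta=\xi^o .
\end{equation}

Let $\tau$ have depth $j\equiv(o+1)\ell\pmod H$. Among the levels $j,\dots,j+H-1$, exactly the last $\ell$ have color $o$. Let $\sigma$ and $\tau'$ range over the subclasses of $\tau$ of depths $j+H-\ell$ and $j+H$ that contain active keys. Then $T_\tau=\sum_{\tau'}\lambda_{\tau'}T_{\tau'}$. The coefficients depend only on the set of active keys in $\tau$, and for $\tau'\subseteq\sigma$ they satisfy
\[
|\lambda_{\tau'}|=(w_\sigma/w_\tau)^{1/r-1/p}\,(w_{\tau'}/w_\sigma)^{1-1/p}.
\]

Fix $P$ and replace it on $\tau$ by $P+Q\circ y$, where $y$ is the local coordinate of $\tau$ and $Q$ is uniform in $G$. The active set does not change, and $z_x(P(x))$ is multiplied by $e(cQ(y(x)))$. The polynomial $cQ$ is uniform in $G$. As a function of $cQ$, the sum $T_{\tau'}$ is adapted to the class $y(\tau')$, which has depth $H$.

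Let $t_{\tau'}$ be the $p$-norm of $T_{\tau'}$ over $Q$. Lemma~\ref{lem:window} and two applications of H\"older's inequality give
\begin{align*}
(\E_Q|T_\tau|^p)^{1/p}
&\le\Bigl(\sum_\sigma\Bigl(\sum_{\tau'\subseteq\sigma}|\lambda_{\tau'}|\,t_{\tau'}\Bigr)^r\Bigr)^{1/r}\\
&\le\Bigl(\sum_\sigma\Bigl(\frac{w_\sigma}{w_\tau}\Bigr)^{1-r/p}\Bigl(\sum_{\tau'\subseteq\sigma}t_{\tau'}^p\Bigr)^{r/p}\Bigr)^{1/r}
\le\Bigl(\sum_{\tau'}t_{\tau'}^p\Bigr)^{1/p}.
\end{align*}
Take $p$th powers and average over $P$. Adding a constant from $K^{-1}\Z$ to $P$ only rotates these sums. So stability gives $\E|T_\tau|^p\le\sum_{\tau'}\E|T_{\tau'}|^p$, where $\tau'$ now ranges over all subclasses of depth $j+H$.

At large depth every class contains at most one key, and then $|T_\tau|^p\le w_\tau$. By induction, $\E|T_\tau|^p\le\E w_\tau$ at every depth $j\equiv(o+1)\ell\pmod H$. Finally, $T_\Z$ is a combination of the at most $N$ sums $T_\tau$ of depth $(o+1)\ell$, with coefficients of modulus at most $1$. This proves \eqref{eq:offset}.

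There are finitely many possible active sets. So $T_\Z(\zeta)$ is a finite sum of fixed bounded random variables, each multiplied by the exponential of an affine function of $\zeta$ with real coefficients. By the three lines theorem, the function
\[
\xi\mapsto\sup_{\operatorname{Re}\zeta=\xi}\|T_\Z(\zeta)\|_p
\]
is log-convex on $\mathbb R^g$. The average of $\xi^0,\dots,\xi^{g-1}$ is $(\kappa,\dots,\kappa)$. Hence \eqref{eq:offset} gives the lemma with $C=N$. \qed
\end{proof}

It remains to prove Lemma~\ref{lem:window}. We need the following form of Fact~\ref{fact:W}, which is derived by standard steps in the appendix.

\begin{lemma}\label{lem:dec}
For every $\eps>0$ there is $C=C(d,\eps)$ such that the following holds for all $1\le j\le H$ and $p\ge2s$. If $F_\sigma:G\to\C$ is $\sigma$-adapted for each class $\sigma$ of depth $j$, then
\[
\Bigl\|\sum_\sigma F_\sigma\Bigr\|_p^p\le CN^\eps\Bigl(\sum_\sigma\|F_\sigma\|_p^{p/(p-s)}\Bigr)^{p-s}.
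\]
\end{lemma}

\begin{proof}[of Lemma~\ref{lem:window}]
We fix the constants in the following order.
\begin{itemize}
\item Choose $\eps>0$ with $\eps g\nu/(s-\nu)\le1/2$, and let $\Gamma=CN^\eps$ be the factor in Lemma~\ref{lem:dec}.
\item Choose $\ell$ so large that $(2\Gamma)^{\nu/(s-\nu)}\le q^\ell/2$. This is possible because $N=q^{g\ell}$.
\item Choose $0<\eta\le1/2$ with $\nu\eta\ln(eN/\eta)\le1/16$.
\item Let $p$ be an even integer that is large in terms of all of these.
\end{itemize}

Write $F_\sigma=\sum_{\tau\subseteq\sigma}F_\tau$ and $F=\sum_\sigma F_\sigma$. Scale so that $\sum_\sigma a_\sigma=1$, and let $\Ent=\sum_\sigma a_\sigma\ln(1/a_\sigma)$ be the entropy of these weights. By Jensen's inequality, $\sum_\sigma a_\sigma^r\ge e^{-(r-1)\Ent}$. It is therefore enough to show
\begin{equation}\label{eq:goal}
\|F\|_p^p\le e^{-\nu\Ent}.
\end{equation}
We prove \eqref{eq:goal} in all but one subcase, where we prove the lemma directly.

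\smallskip\noindent\emph{Case 1: $e^{(s-\nu)\Ent}\ge2\Gamma$.}
Let $\theta=s/(p-s)$. We have $e^{-x}\le1-x+x^2$ for $x\ge0$, and $a\ln^2a\le1$ for $0<a\le1$. Hence $\sum_\sigma a_\sigma^{1+\theta}\le1-\theta\Ent+\theta^2N$. For large $p$, Lemma~\ref{lem:dec} gives
\[
\|F\|_p^p\le\Gamma e^{-s\Ent+s\theta N}\le2\Gamma e^{-s\Ent}\le e^{-\nu\Ent}.
\]

\smallskip\noindent\emph{Case 2: $e^{(s-\nu)\Ent}<2\Gamma$ and $\max_\sigma a_\sigma\le1-\eta$.}
By the choice of $\ell$ we have $e^{-\nu\Ent}\ge2q^{-\ell}$. There are two classes $\tau_1,\tau_2$ of depth $H$ that lie in different classes $\sigma$ and have $\|F_{\tau_i}\|_p\ge\eta/N^2$.

Let $V(y)=by/N$ with $b$ uniform in $[N]$. It is constant on every class of depth $H$. The elements of $\tau_1$ and $\tau_2$ are incongruent modulo $q^{H-\ell}$. So $e(V(\tau_1)-V(\tau_2))$ is uniform on the $M$th roots of unity, for some $q^\ell\le M\le N$.

Fix $Q$ and let $f_\tau=|F_\tau(Q)|$. Suppose $f_{\tau_1}$ and $f_{\tau_2}$ are nonzero. With probability at least $1-1/M$, the angle between $F_{\tau_1}(Q+V)$ and $F_{\tau_2}(Q+V)$ is at least $\pi/N$. Their sum then has modulus at most
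\[
f_{\tau_1}+f_{\tau_2}-\delta\min(f_{\tau_1},f_{\tau_2}),\qquad\text{where }\delta=2-2\cos\frac{\pi}{2N}\in(0,1).
\]
This bound is trivial if $f_{\tau_1}$ or $f_{\tau_2}$ is zero. Thus
\[
\E_V|F(Q+V)|^p\le q^{-\ell}\Bigl(\sum_\tau f_\tau\Bigr)^p+\sum_{i=1,2}\Bigl(\sum_\tau f_\tau-\delta f_{\tau_i}\Bigr)^p .
\]
Averaging over $Q$ and using Minkowski's inequality, we get
\[
\|F\|_p^p\le q^{-\ell}+2(1-\delta\eta/N^2)^p\le2q^{-\ell}
\]
for large $p$. This gives \eqref{eq:goal}.

\smallskip\noindent\emph{Case 3: $a_{\sigma_0}=1-t$ for some $\sigma_0$, with $t<\eta$.}
We may assume $t>0$. Let $X=F_{\sigma_0}$ and $Y=F-X$, so that $\|X\|_p\le1-t$ and $\|Y\|_p\le t$.

Pick $y_0\in\sigma_0$ and let $V(y)=b(y-y_0)/q^{H-\ell}$, with $b$ uniform in $[q^{H-\ell}]$. Then $X(Q+V)=X(Q)$ and $\E_VY(Q+V)=0$. It follows that $\E[|X|^{p-2}\overline XY]=0$. By Taylor's theorem, all complex $x,y$ satisfy
\[
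|x+y|^p\le|x|^p+p|x|^{p-2}\operatorname{Re}(\overline xy)+\tfrac12p^2|y|^2(|x|+|y|)^{p-2}.
\]
Let $v=\min(t,1/(8p))$, and apply this to $X$ and $(v/t)Y$. By H\"older's inequality and $t\le1/2$,
\[
\|X+(v/t)Y\|_p^p\le(1-t)^p+\tfrac12p^2v^2(1-t+v)^{p-2}\le(1-t)^p(1+3p^2v^2).
\]
Therefore
\begin{equation}\label{eq:smooth}
\|F\|_p\le(1-t)(1+3pv^2)+t-v .
\end{equation}

If $v=1/(8p)$, then \eqref{eq:smooth} gives $\|F\|_p\le1-v/2$, so $\|F\|_p^p\le e^{-1/16}$. Since $\Ent\le t\ln(eN/t)$, the choice of $\eta$ gives \eqref{eq:goal}.

If $v=t\le1/(8p)$, then \eqref{eq:smooth} gives $\|F\|_p^r\le(1-t)^r+4pt^2$ for large $p$. On the other hand, $\sum_\sigma a_\sigma^r\ge(1-t)^r+N^{1-r}t^r$ by convexity. The lemma follows because
\[
4p\,t^{2-r}N^{r-1}\le\tfrac12(8pN)^{r-1}\le1
\]
for large $p$, as $r-1=\nu/(p-\nu)$. \qed
\end{proof}

\subsection{Lower bound}

Let $S=[n]$ and $I_x=[-1/4,1/4]$ for all $x$, so that $\mu=n/2$. If every $\theta_j$ is within $1/(4kn^j)$ of $0$, then $L=n$. Hence
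\[
\Pr(L-\mu\ge\mu)\ge\prod_{j<k}\frac1{2kn^j}=(2k)^{-k}\,n^{-\binom k2}.
\]
So \eqref{eq:main} fails for $\kappa>\binom k2$. This completes the proof of Theorem~\ref{thm:main}.

\section{Largest bucket size}

For the function \eqref{eq:scheme} with $m=n$, the keys of a bucket have $A(x)/R$ in an arc of length $1/n$. For $(A(x)\bmod R)\bmod n$, the same is true of the polynomial $n^{-1}A\bmod R$, which is distributed as $A$. It is therefore enough to bound the number of keys with $A(x)/R$ in such arcs, and this covers both versions.

\subsection{Wide moduli}

\begin{proof}[of Theorem~\ref{thm:bucket}(a)]
Under the coupling that gave \eqref{eq:couple}, the keys of a given bucket have $P(x)$ in a fixed arc of length $2/n$. Apply Theorem~\ref{thm:main}(a) with $\mu=2$ and take a union bound over the buckets. For $M\ge4$, some bucket has at least $M$ keys with probability $O(n/M^{1+\kappa})$. Summing over $M$, the expected largest size is $O(n^{1/(1+\kappa)})$. Now take $\kappa$ close enough to $\binom k2$. \qed
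\end{proof}

\subsection{Arbitrary prime moduli}

This part does not use Theorem~\ref{thm:main}. We follow Knudsen~\cite{K} in multiplying the hash function by small primes, and we count $k$-tuples where he counts pairs.

\begin{proof}[of Theorem~\ref{thm:bucket}(b)]
For an integer $D\ge2$, let $\pi_D$ be the probability that some arc of length $1/n$ contains $A(x)/R$ for at least $6kD$ keys. We show that
\begin{equation}\label{eq:pi}
\pi_D\le 1/n+O(n\log n/D^{k+1}).
\end{equation}
Since $\pi_D=0$ for $D\ge n/8$, the theorem then follows by summing over $D$. So let $D<n/8$.

Suppose first that $R\le nD$. Then an arc of length $1/n$ contains at most $D+1$ multiples of $1/R$. Each is attained by at most $k-1$ keys unless $A$ is constant, which has probability $R^{1-k}\le1/n$. This gives \eqref{eq:pi}.

Now let $R>nD$. Cut $\T$ into $nD$ equal cells, and let $M_J$ be the number of keys with $A(x)/R$ in the cell $J$. A key falls in a given cell with probability at most $2/(nD)$. Let $Z$ be the number of ordered $k$-tuples of distinct keys that share a cell. By $k$-independence, $\E Z\le2^knD^{1-k}$.

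Call a prime $b\in(D/2,D]$ \emph{heavy} if some arc of length $1/n$ contains $bA(x)/R$ for at least $6kD$ keys. Since $bA$ is distributed as $A$, each such prime is heavy with probability $\pi_D$.

For a heavy $b$, fix such an arc. Its preimage under multiplication by $b$ consists of $b$ arcs, each of length less than $2/(nD)$. These meet at most $3D$ cells. Let $\mathcal J_b$ be the set of those cells that have $M_J\ge k$. Then $\sum_{J\in\mathcal J_b}M_J\ge3kD\ge6D$.

The difference of two points in cells of $\mathcal J_b$ is within $4/(nD)$ of a multiple of $1/b$. For primes $b\ne b'$, a multiple of $1/b$ and a multiple of $1/b'$ are either both $0$ in $\T$ or at least $1/D^2>8/(nD)$ apart. So any two points in cells common to $\mathcal J_b$ and $\mathcal J_{b'}$ are within $4/(nD)$ of each other. Hence $|\mathcal J_b\cap\mathcal J_{b'}|\le8$.

Let $m_J$ be the number of heavy $b$ with $J\in\mathcal J_b$. Then $\sum_{J\in\mathcal J_b}m_J\le11D$, and the Cauchy--Schwarz inequality gives
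\[
\sum_{J\in\mathcal J_b}\frac{M_J^2}{m_J}\ge\frac{(6D)^2}{11D}\ge2D .
\]
A cell with $M_J\ge k$ contributes at least $M_J^2/2$ to $Z$. Summing over the heavy primes shows that $Z$ is at least $D$ times their number. There are $\Omega(D/\log D)$ primes in $(D/2,D]$, so $\E Z=\Omega(\pi_DD^2/\log D)$. Comparing with the upper bound on $\E Z$ gives \eqref{eq:pi}. \qed
\end{proof}

\section{Linear probing}

We use the usual reduction from long runs to overloaded intervals~\cite{PPR,PT}. A \emph{run} is a maximal interval of occupied cells. Exactly $\ell$ keys hash into a run of length $\ell$. An operation on $x_0$ makes at most $\ell+1$ probes, where $\ell$ is the length of the run containing $h(x_0)$, or $0$ if there is none. Building the table makes at most $\sum\ell^2$ probes, where the sum is over the final runs.

\begin{proof}[of Theorem~\ref{thm:lp}]
Let $\eta=(1-\alpha)/8$, and let $D\ge1/\eta$ be a power of two. A \emph{grid arc} is the image in $\T$ of a real interval of length at most $\min(1,4D/m)$ whose endpoints are multiples of $\eta D/m$. It is enough to consider $O(m/D)$ grid arcs, of which $O(1)$ contain any given point. Call a grid arc $I$ \emph{overloaded} if at least $n|I|+\eta D$ keys have $P(x)\in I$. In part (b) we do not count $x_0$ among these keys.

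Consider a run of length $\ell\in[D,2D)$. By \eqref{eq:couple}, every key that hashes into it has $P(x)$ in an arc of length $(\ell+1)/m$. This arc lies in a grid arc $I$ of length at most $(1+3\eta)\ell/m$. We have $n|I|\le(1-5\eta)\ell$, while $I$ receives at least $\ell-1\ge(1-\eta)\ell$ counted keys. So $I$ is overloaded.

For (a), apply Theorem~\ref{thm:main}(a) with $\kappa=2$, $\mu\le4Dn/m$ and $t=\eta D$. A grid arc is overloaded with probability $O((n/m)D^{-2})$, and it accounts for $O(1)$ runs of length at least $D$. The expected number of runs with length in $[D,2D)$ is therefore $O(n/D^3)$. Summing over $D$, and adding $O(n)$ for the short runs, gives $\E\sum\ell^2=O(n)$.

For (b), condition on $P(x_0)$. If the run contains $h(x_0)$, then $I$ contains $P(x_0)$, which leaves $O(1)$ choices for $I$. By Theorem~\ref{thm:main}(b), each is overloaded with probability $O(D^{-\kappa})$. Summing over the powers of two from $D$ upwards gives the tail bound. Since $\binom{k-1}2\ge3$, we may take $\kappa=5/2$, which bounds the mean and the variance. \qed
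\end{proof}

\section{Min-wise hashing}

As in~\cite{KS}, we condition on the hash value of $x_0$ and bound the probability that the interval below it is empty.

\begin{proof}[of Theorem~\ref{thm:min}]
Condition on $P(x_0)=t\in[0,1)$, and suppose $t>3/m$. By \eqref{eq:couple} we have $h(x_0)>mt-2$. Also by \eqref{eq:couple}, every key with $P(x)\in[1/m,t-2/m)$ has $h(x)<mt-2$. So $h(x_0)\le\min h(S)$ is possible only if this arc receives no key of $S$.

The arc is expected to receive $\mu=n(t-3/m)$ keys. By Theorem~\ref{thm:main}(b) with $\kappa=2$, it receives none with probability $O(\mu^{-2})$. Hence
\[
\Pr\bigl(h(x_0)\le\min h(S)\bigr)\le\frac3m+\int_0^1\min\Bigl(1,\frac{O(1)}{(nt)^2}\Bigr)dt=O\Bigl(\frac1n\Bigr),
\]
as claimed. \qed
\end{proof}

\appendix
\section{Appendix}

\subsection{Proof of Lemma~\ref{lem:dec}}

We remove the weights from Fact~\ref{fact:W}, extend it to adapted functions by rescaling, and then interpolate. Constants depend only on $d$ and $\eps$.

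\smallskip\noindent\emph{Removing the weights.}
In Fact~\ref{fact:W}, let $(z_y)$ be supported on $[q^B]$. By orthogonality, $\rho_\tau=\|F_\tau\|_2^2\le\|F_\tau\|_{2s}^2$. Pick two new integers in $\tau$ that are congruent modulo $q^B$, and give them opposite coefficients. This leaves $F_\tau$ unchanged and increases $\rho_\tau$ by any amount we like. We can thus arrange that $\rho_\tau=\|F_\tau\|_{2s}^2$ for all $\tau$. Fact~\ref{fact:W} then yields
\begin{equation}\label{eq:l2}
\Bigl\|\sum_\tau F_\tau\Bigr\|_{2s}^2\le Cq^{\eps B}\sum_\tau\|F_\tau\|_{2s}^2 .
\end{equation}

\smallskip\noindent\emph{Rescaling.}
Let the $F_\sigma$ be as in Lemma~\ref{lem:dec}. For a class $\tau$ of depth $i\le j$, put $F_\tau=\sum_{\sigma\subseteq\tau}F_\sigma$. Suppose $i<j$, let $B=j-i$, and let $y$ be the local coordinate of $\tau$.

Let $V$ be uniform in $G_{q^B}$, represented with coefficients in $[0,1)$. The polynomial $V\circ y$ has coefficients in $q^{-B-di}\Z$, so it defines an element of $G$. It is constant on each $\sigma\subseteq\tau$, with value $V(y_\sigma)$. Here $y_\sigma\in[q^B]$ is the residue of $y(\sigma)$ modulo $q^B$. Therefore
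\[
F_\tau(Q+V\circ y)=\sum_{\sigma\subseteq\tau}F_\sigma(Q)\,e(V(y_\sigma)).
\]
Apply \eqref{eq:l2} for each fixed $Q$. Then take the $s$-norm over $Q$ and use Minkowski's inequality. Since $Q+V\circ y$ is uniform in $G$, we obtain
\[
\|F_\tau\|_{2s}^2\le Cq^{\eps B}\sum_{\tau'}\|F_{\tau'}\|_{2s}^2 ,
\]
where $\tau'$ ranges over the subclasses of $\tau$ of depth $i+\lceil B/d\rceil$.

Start at $i=0$ and repeat this step. Each step multiplies the remaining depth $B$ by at most $1-1/d$. So there are at most $1+d\ln j$ steps, and the values of $B$ sum to at most $dj$. The total factor is at most $C^{1+d\ln j}q^{d\eps j}=O(N^{(d+1)\eps})$. After renaming $\eps$, this is the lemma for $p=2s$.

\smallskip\noindent\emph{Interpolation.}
For any $f:G\to\C$, define $\Pi_\sigma f(Q)=\E_V[e(-V(\sigma))f(Q+V)]$, where $V$ is uniform in the subgroup of polynomials that are constant on $\sigma$. The operator $\Pi_\sigma$ is a projection onto the $\sigma$-adapted functions, and it does not increase any $p$-norm.

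Consider the linear map $(f_\sigma)\mapsto\sum_\sigma\Pi_\sigma f_\sigma$. By the case $p=2s$, its norm from $\ell^2(L^{2s})$ to $L^{2s}$ is at most $(CN^\eps)^{1/(2s)}$. Its norm from $\ell^1(L^\infty)$ to $L^\infty$ is at most $1$. By the Riesz--Thorin theorem for mixed norms~\cite{BP}, its norm from $\ell^{p/(p-s)}(L^p)$ to $L^p$ is at most $(CN^\eps)^{1/p}$ for every $p\ge2s$. Taking $f_\sigma=F_\sigma$ proves the lemma. \qed

\end{document}
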